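# The sharp stability threshold for three-dimensional compressible Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that plane Couette flow for the three-dimensional isentropic compressible Navier–Stokes equations is globally stable under Sobolev perturbations of size $c\nu$, at every fixed Mach number. The exponent $1$ is optimal, and the best previous exponent was $3/2$. Only the streamwise averages of the density and of the two transverse velocities need to be $O(\nu)$. The rest of the perturbation may have size $\nu^{5/6+\delta}$.

## 1. Introduction

On $\mathbb T\times\mathbb R\times\mathbb T$, with arbitrary fixed periods, consider
$$
\partial_t\rho+\operatorname{div}(\rho\mathbf u)=0,\qquad \rho(\partial_t\mathbf u+\mathbf u\cdot\nabla\mathbf u)+\nabla P(\rho)=L\mathbf u,\qquad L=\nu\Delta+\nu_1\nabla\operatorname{div}. \tag{1.1}
$$
The pressure $P$ is smooth near $1$ with $P'(1)>0$, and $0\le\nu_1\le C_*\nu$. Constants may depend on $P$, $C_*$ and the periods, but never on $\nu$. The perturbation of Couette flow is
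$$f=(\phi,v)=(\rho-1,\ \mathbf u-ye_1).$$
We write $\bar f$ for its average in $x$, and $f^{\ne}=f-\bar f$. The threshold problem asks for the smallest $\beta$ such that perturbations of size $o(\nu^\beta)$ stay small for all time as $\nu\to0$.

### Previous results

For incompressible flow in three dimensions, Bedrossian, Germain and Masmoudi proved $\beta\le 3/2$ in Sobolev spaces [2] and $\beta\le1$ in Gevrey classes [3]. Wei and Zhang [13] reached $\beta\le1$ in Sobolev spaces. Chen, Wei and Zhang [4] did so in a channel.

For compressible flow, the linear theory is due to Antonelli, Dolce and Marcati [1] in two dimensions and to Zeng, Zhang and Zi [14] in three. The shear amplifies sound waves by a factor $\nu^{-1/6}$ before viscosity damps them. For the nonlinear two-dimensional problem, Huang, Li and Xu [7] proved $\beta\le11/3$, and M. Li, C. Wang and Zhifei Zhang [9] proved $\beta\le1$.

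In three dimensions the best result known to us is that of R. Li, F. Wang, L. Xu and Zeren Zhang [10]. They prove stability for data of size $c\nu^{3/2}$ in $H^5$, under additional $L^1$ and antiderivative conditions.

### New results

**Theorem 1 (stability).** *Let $0<\delta<1/6$. There are an integer $N$ and constants $\nu_0,c,C>0$ with the following property. Suppose that $0<\nu\le\nu_0$ and*
$$
\varepsilon:=\|f(0)\|_{H^N}\le\nu^{5/6+\delta},\qquad \varepsilon_0:=\|(\bar\phi,\bar v_2,\bar v_3)(0)\|_{H^N}\le c\nu .
$$
*Then (1.1) has a unique global solution $f\in C([0,\infty);H^N)$. With $a=\nu^{-1}\varepsilon_0+\nu^{-5/6}\varepsilon$, it satisfies for all $t\geq0$*
$$
\nu^{-1}\|(\bar\phi,\bar v_2,\bar v_3)\|_{H^5}+\|\nabla\bar v_1\|_{H^4}\le Ca,
$$
$$
\|f^{\ne}\|_{L^2\cap L^\infty}+\nu^{1/3}\|\nabla f^{\ne}\|_{L^2\cap L^\infty}\le C\nu^{-1/6-\delta}\varepsilon\, e^{-c\nu^{1/3}t}.
$$
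*Moreover, $(\phi,v_2,v_3,\nabla f)\to0$ in $L^\infty$ as $t\to\infty$.*

In particular, every perturbation with $\|f(0)\|_{H^N}\le c\nu$ is covered. To state optimality, take $N$ from Theorem 1 with $\delta=1/12$, and define
$$
\mathcal A(\varepsilon,\nu)=\sup_{\|f(0)\|_{H^N}\le\varepsilon}\ \sup_t\ \|(\phi,v_2,v_3,\nabla f)(t)\|_{L^2\cap L^\infty},
$$
where $t$ ranges over the lifespan of the solution.

**Theorem 2 (the threshold is exactly $1$).** *For small $\nu$,*
$$
\mathcal A(\varepsilon,\nu)\le C\varepsilon/\nu\quad(\varepsilon\le c\nu),\qquad \mathcal A(\varepsilon,\nu)\ge c\min(1,\varepsilon/\nu)\quad(\varepsilon\le c).
$$
*Consequently, $\mathcal A(\varepsilon(\nu),\nu)\to0$ as $\nu\to0$ if and only if $\varepsilon(\nu)=o(\nu)$.*

Theorem 1 also applies to two-dimensional data. For smooth data it enlarges the size allowed in [9] for $f^{\ne}$ from $\nu$ to $\nu^{5/6+\delta}$. The exponent $5/6$ appears in [9] as a formal lower limit for closing energy estimates.

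**Scope.** The index $N$ is large and we do not optimize it. We assume no $L^1$ condition, and accordingly control $\bar v_1$ only through its gradient. The lower bound in Theorem 2 is the lift-up effect [5]. It gives a departure of order one from Couette flow, and does not assert turbulence. We do not claim that $5/6$ is optimal.

### Method

Up to a time $T_1\sim\nu^{-1/3}\log(1/\nu)$ we perturb around Couette flow (Section 3). The worst interaction is the transport of vorticity by the amplified sound waves, and we remove it by a normal form.

At time $T_1$, the part $f^{\ne}$ is smaller than any prescribed power of $\nu$. From then on we need only the *linear* stability of the streak $y+\bar v_1(t,y,z)$, and we can afford to lose any fixed power of $\nu$. With that freedom, one Fourier multiplier suffices (Section 4).

Several ingredients come from earlier work. The unknown $\Delta W_2$ below is that of [1, 14, 10]. Recovering the streamwise solenoidal velocity from the other two components follows [13]. Normal forms go back to [12], and a related integration by parts in time appears in [10]. Our monotone weights are in the spirit of the multipliers of [2] and the escape functions of [6]. The cross terms that damp the density are those of [8, 11].

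## 2. Preliminaries

Rescaling length and velocity, we may assume $P'(1)=1$. Throughout, $\nu$ is small and $\|\cdot\|$ is the $L^2$ norm. Put
$$D=\partial_t+y\partial_x,\qquad D_\nu=D-\nu\Delta,\qquad \nu_2=\nu+\nu_1.$$
The perturbation solves
$$
\begin{aligned}
D\phi+\operatorname{div}v&=g:=-\operatorname{div}(\phi v),\\
Dv+v_2e_1+\nabla\phi-Lv&=F:=-v\cdot\nabla v-\nabla\Phi(\phi)-G(\phi)Lv,
\end{aligned}\tag{2.1}
$$
where $G(\phi)=\phi/(1+\phi)$ and $\Phi(\phi)=\int_0^\phi\big(\frac{P'(1+r)}{1+r}-1\big)dr=O(\phi^2)$.

Let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$ and $\mathbb P=I-\mathbb Q$. Write $v=w+\nabla\psi$ with $w=\mathbb Pv$. Since $[D,\partial_y]=-\partial_x$,
$$
\begin{aligned}
D\phi+\Delta\psi&=g,\\
D\psi+\phi-\nu_2\Delta\psi+2\partial_x\Delta^{-1}w_2&=\Delta^{-1}\operatorname{div}F,\\
D_\nu w_2-2\partial_x\partial_y\Delta^{-1}w_2-\partial_x\psi&=(\mathbb PF)_2,\\
D_\nu w_3-2\partial_x\partial_z\Delta^{-1}w_2&=(\mathbb PF)_3 .
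\end{aligned}\tag{2.2}
$$

Fix $\phi_*\in(0,1/4)$ such that $P$ is smooth and $P'>0$ on $[1-2\phi_*,1+2\phi_*]$. In the coordinates $(x-ty,y,z)$, the system is symmetrizable hyperbolic–parabolic. The standard local theory [8, 11] gives a unique solution in $C_tH^N$ with $v\in L^2_tH^{N+1}$. It continues as long as $\|f\|_{H^N}$ stays bounded and $|\phi|\le\phi_*$. Top-order energy identities are justified by mollification.

**Lemma 3 (crude high-order bound).** *Suppose that on $[0,t]$*
$$
\|\phi\|_{L^\infty}\le\phi_*,\qquad\|\nabla f\|_{L^\infty}+\nu\|\nabla^2v\|_{L^\infty}\le1. \tag{H}
$$
*Then, for $2\le n\le N$,*
$$\|\nabla^nf(t)\|\lesssim\|f(0)\|_{H^n}+\nu^{-n/2}\sup_{[0,t]}\|\nabla f\|.$$

*Proof.* Let $D_{\mathbf u}=\partial_t+\mathbf u\cdot\nabla$ and $|\alpha|=j\ge1$. The Moser commutator estimate and (H) give
$$
\begin{aligned}
D_{\mathbf u}\partial^\alpha\phi+\rho\operatorname{div}\partial^\alpha v&=O_{L^2}(\|\nabla^jf\|),\\
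D_{\mathbf u}\partial^\alpha v+\rho^{-1}P'(\rho)\nabla\partial^\alpha\phi-\rho^{-1}L\partial^\alpha v&=O_{L^2}(\|\nabla^jf\|+\nu\|\nabla^{j+1}v\|).
\end{aligned}
$$
Set
$$
\mathcal E_n=\sum_{|\alpha|=n}\int\frac{P'(\rho)}\rho|\partial^\alpha\phi|^2+\rho|\partial^\alpha v|^2,\qquad I_n=\sum_{|\alpha|=n-1}\int\partial^\alpha v\cdot\nabla\partial^\alpha\phi .
$$
Integration by parts yields
$$
\begin{aligned}
\dot{\mathcal E}_n+c\nu\|\nabla^{n+1}v\|^2&\le C\|\nabla^nf\|^2,\\
\dot I_n+c\|\nabla^n\phi\|^2&\le C\big(\|\nabla^nv\|^2+\|\nabla^{n-1}f\|^2+\nu^2\|\nabla^{n+1}v\|^2\big).
\end{aligned}
$$
For a large constant $C'$, the quantity $\mathcal E=\mathcal E_n+C'I_n$ therefore satisfies
$$
\dot{\mathcal E}+\mathcal E+\tfrac c2\nu\|\nabla^{n+1}v\|^2+\|\nabla^n\phi\|^2\le C\big(\|\nabla^nv\|^2+\|\nabla^{n-1}f\|^2\big).
$$
By interpolation, the right side is at most the last two terms on the left plus $C\nu^{1-n}\|\nabla f\|^2$. Also $\|\nabla^nf\|^2\lesssim\mathcal E+C\|\nabla f\|^2$. Gronwall's inequality concludes the proof. ∎

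## 3. Up to the enhanced dissipation time

**Proposition 4.** *Fix $m,K\ge1$ and $0<\delta<1/6$, and put $T_1=K\nu^{-1/3}\log(1/\nu)$. There is $N$ such that the following holds for small $\nu$. If $\varepsilon\le\nu^{5/6+\delta}$, the solution exists on $[0,T_1]$, satisfies (H), and obeys*
$$
\|f^{\ne}\|_{L^2\cap L^\infty}+\nu^{1/3}\|\nabla f^{\ne}\|_{L^2\cap L^\infty}\le\nu^{-1/6-\delta}\varepsilon e^{-\nu^{1/3}t}, \tag{3.1}
$$
$$
\|\bar v_1\|_{H^m}\le\nu^{-1/3-\delta}\varepsilon,\qquad\|(\bar\phi,\bar v_2,\bar v_3)\|_{H^m}\lesssim\varepsilon_0+\nu^{-2/3-\delta}\varepsilon^2. \tag{3.2}
$$

### 3.1. Weights and norms

Put
$$T=\nu^{-1/3},\qquad\lambda=\nu^{-\delta'},\qquad R=\lambda T^{3/2}.$$
We write $A\lessapprox B$ if $A\lesssim\lambda^{C_0}B$ for an absolute constant $C_0$. Thus $T_1\lessapprox T$. We take $\delta'$ to be a small absolute multiple of $\delta$, so that all these losses are below $\nu^{-\delta/4}$ and $\nu R^{3/2}\to0$. Fix an integer $s\ge m+3$ that also exceeds a large absolute constant.

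Label Fourier modes by $\Xi=(k,\eta_0,l)$. The physical frequency at time $t$ is
$$\xi=(k,\eta,l)=(k,\eta_0-kt,l).$$
In pointwise formulas, a function stands for its Fourier transform at $\xi$, regarded as a function of $(t,\Xi)$. Then $D$ becomes $\partial_t$, and products become convolutions in $\Xi$. Weights act as Fourier multipliers. Define
$$
\Lambda=\langle\xi\rangle,\qquad\kappa=\langle(k,l)\rangle,\qquad\tau=\Lambda/\kappa,
$$
$$
\mu=\begin{cases}\min(\tau,T),&k\eta\ge0,\\1,&k\eta<0,\end{cases}\qquad
\ell=\begin{cases}\kappa/\langle k\rangle,&k\ne0,\\T+\kappa,&k=0.\end{cases}
$$
The weight $\mu$ accounts for the amplification still ahead of a mode that has not yet reached $\eta=0$. The weight $\ell$ accounts for lift-up. We also use
$$
J=1+\Lambda/T,\qquad p=(TJ/\kappa)^{1/2},\qquad\gamma=(J^2+\langle k\rangle^{2/3})/T,\qquad\Theta=T^{5/2}\gamma .
$$
These satisfy
$$
\begin{gathered}
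1\le\mu\le\tau\le p^2,\qquad\mu\kappa\le\Lambda\le TJ,\qquad\kappa p\le TJ,\qquad\nu\Lambda^2\le J^2/T\le\gamma,\\
T^{3/2}J^2\le\Theta,\qquad T\langle k\rangle p\le T^{3/2}(J\langle k\rangle)^{1/2}\le\Theta .
\end{gathered}\tag{3.3}
$$
On $|\xi|\le R$ we have $J\lessapprox T^{1/2}$.

We work on $[0,t_*]\subset[0,T_1]$. Let $\mathsf e_k(t)=e^{t/T}$ for $k\ne0$, and $\mathsf e_0=1$. Let $\mathcal G(t,t')=\exp(-\frac\nu8\int_{t'}^t|\xi|^2)$, and let $\mathbf 1_R$ be the indicator of $|\xi|\le R$. Define
$$
\|Q\|_{\mathcal S}=\Big\|\langle\Xi\rangle^s\sup_t\mathsf e_k|Q|\Big\|_{L^2_\Xi},\qquad
\|Q\|_{\mathcal N}=\Big\|\langle\Xi\rangle^s\sup_t\int_0^t\mathcal G(t,t')\,(\mathsf e_k\mathbf 1_R|Q|)(t')\,dt'\Big\|_{L^2_\Xi}.
$$
For $k\ne0$, direct integration gives
$$
\int_{t'}^t|\xi|^2\ge\frac{k^2(t-t')^3}{12},\qquad\int_{\mathbb R}\frac{|k|\kappa}{|\xi|^2}\,dt\lesssim1,\qquad\int_0^{T_1}\frac{|k|}\Lambda\,dt\lessapprox1. \tag{3.4}
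$$
Since $\gamma\lesssim\nu|\xi|^2+(\nu k^2)^{1/3}+1/T$, we have $\int_0^t\mathcal G\gamma\,dt'\lessapprox1$ for every $k$. Hence
$$
\|Q\|_{\mathcal N}\lessapprox\|\mathbf 1_RQ/\gamma\|_{\mathcal S}. \tag{3.5}
$$

For a vector $X$, put $X^h=(X_1,0,X_3)$, and similarly $\nabla_h=(\partial_x,0,\partial_z)$. Define
$$
[X]=\Big(\frac{\langle k\rangle}\kappa X_1,\ X_3\Big),\qquad|X|_*=\mu\Big(\frac{|X_1|}\ell+\frac{|X_2|}\tau+|X_3|\Big)\lesssim\mu|[X]|+|X_2|.
$$
We have
$$(\mathbb PX)_2=\frac{(k^2+l^2)X_2-\eta(kX_1+lX_3)}{|\xi|^2},\qquad(\mathbb PX)_3=X_3-\frac{l\,\xi\cdot X}{|\xi|^2}.$$
These formulas imply
$$
|(\mathbb PX)_2|\lesssim\frac{|X|}\tau,\qquad\mu\Big(\frac{|(\mathbb PX)_1|}\ell+\tau|(\mathbb PX)_2|+|(\mathbb PX)_3|\Big)\lesssim|X|_* . \tag{3.6}
$$
For the first component we used $\xi\cdot\mathbb PX=0$ if $k\ne0$, and $(\mathbb PX)_1=X_1$ if $k=0$.

### 3.2. The unknowns and a product rule

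Let $\iota$ be the multiplier equal to $0$ on $\{k=0,\ |\xi|<1\}$ and to $1$ elsewhere. Set
$$
\chi=\iota(\nu\psi-\Delta^{-1}\phi),\qquad W=w+(\partial_y\chi,-\partial_x\chi,0).
$$
The field $W$ is divergence free. Define
$$
\mathcal Y=\begin{cases}\tau^{-1/2}(|\phi|+|\xi||\psi|)+\mu\big(|W_1|/\ell+\tau|W_2|+|W_3|\big),&|\xi|\le R,\\ \Lambda^2|f|,&|\xi|>R,\end{cases}
\qquad E=\|\mathcal Y\|_{\mathcal S}.
$$
Always $\mathcal Y\lesssim\Lambda^2|f|$. **We assume the bootstrap bound $E\le T^{-5/2}$.**

Write $Q\prec_j\mathfrak a$ if $\|Q/\mathfrak a\|_{\mathcal S}\lessapprox E^j$. By the bootstrap bound, $Q\prec_{j+1}\mathfrak a$ implies $Q\prec_jT^{-5/2}\mathfrak a$.

The normal form uses
$$
\sigma=\partial_yv^h-\nabla_hv_2-\phi e_1,\qquad\zeta=\partial_y\Lambda^{-2}\phi,\qquad r=w_2+\Lambda^{-2}\partial_y\psi-[D,\partial_y\Lambda^{-2}]\phi .
$$
Here $\sigma$ is a density-corrected vorticity with $\sigma_2=0$, and $\zeta$ approximates the displacement caused by sound waves. Since $\Lambda^2=1-\Delta$, equations (2.1) give the exact identities
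$$
v_2=D\zeta+r-\partial_y\Lambda^{-2}g, \tag{3.7}
$$
$$
D\sigma=(\partial_zv_3,0,-\partial_xv_3)+\nu\Delta(\sigma+\phi e_1)+\partial_yF^h-\nabla_hF_2-ge_1. \tag{3.8}
$$

**Lemma 5 (sizes).**
$$
\begin{gathered}
\phi,\ v_2,\ \nabla\psi\prec_1\min(p,T),\qquad v_1\prec_1\ell\mu^{-1/2},\qquad v_3\prec_1\mu^{-1/2},\\
\sigma_1\prec_1\ell\Lambda/\mu,\qquad\sigma_3\prec_1\Lambda/\mu,\qquad\zeta\prec_11,\qquad r\prec_11/\tau .
\end{gathered}
$$
*In particular, $v_1\prec_1TJ/\langle k\rangle$, $v\prec_1TJ$, $[v]\prec_1T$ and $[\sigma]\prec_1TJ$.*

*Proof.* For $|\xi|>R$ everything follows from $|f|=\Lambda^{-2}\mathcal Y$. For $|\xi|\le R$ we have $\tau^{1/2}\le\min(p,T)$ and
$$
|\chi|\lesssim\Lambda^{-2}\tau^{1/2}\mathcal Y,\qquad|\nabla_h\psi|\lesssim\tau^{-1/2}\mathcal Y,\qquad|w_2|\le|W_2|+|k\chi|\lesssim\mathcal Y/\tau. \tag{3.9}
$$
Together with $v=W-(\partial_y\chi,-\partial_x\chi,0)+\nabla\psi$, this gives the bounds on $v$. The bounds on $\zeta$ and $r$ follow as well, since $[D,\partial_y\Lambda^{-2}]$ has symbol $O(|k|\Lambda^{-2})$. Next,
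$$
\sigma_1=\partial_yW_1-\partial_xW_2+\partial_z^2\chi-(\Delta\chi+\phi),\qquad\sigma_3=\partial_yW_3-\partial_zW_2-\partial_x\partial_z\chi .
$$
In each formula, all terms after the first are $O(\kappa\mathcal Y)$, and $\kappa\le\Lambda/\mu$. Here we use that $\Delta\chi+\phi=\nu\Delta\psi$ where $\iota=1$, and that $\nu R^{3/2}\le1$.

The final assertions follow from (3.3). For $[\sigma]$ at $k=0$, note that $(T+\kappa)\tau/\mu\le\max(T,\tau)+\Lambda\lesssim TJ$. ∎

Let $\xi_i$ be the physical frequency of $\Xi_i$. Call a positive weight $\mathfrak a$ *tame* if, for an absolute constant $C$,
$$\big(\mathfrak a(\xi_1+\xi_2)/\mathfrak a(\xi_1)\big)^{\pm1}\lessapprox\langle\Xi_2\rangle^C.$$
Since $|\xi_2|\lessapprox T\langle\Xi_2\rangle$, the weights $J,\kappa,\langle k\rangle,p,\gamma$ are tame. So are their sums, products and fixed powers. Only finitely many tame weights occur below.

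**Lemma 6 (products).** *Let $\mathfrak a,\mathfrak b$ be tame, and put $\mathfrak c=\mathfrak a\,\mathfrak b(0)+\mathfrak a(0)\,\mathfrak b$.*

1. *If $Q\prec_i\mathfrak a$ and $Q'\prec_j\mathfrak b$, then $QQ'\prec_{i+j}\mathfrak c$.*
2. *Suppose one factor is independent of $x$, and let $0\le\theta\le1$. If $Q\prec_i\mathfrak a\mu^{-\theta}$ and $Q'\prec_j\mathfrak b\mu^{-\theta}$, then $QQ'\prec_{i+j}\mathfrak c\mu^{-\theta}$.*

*For a vector $Q'$, the same holds with $[Q']$ and $[QQ']$ in place of $Q'$ and $QQ'$.*

*Proof.* By symmetry, consider the part $|\Xi_2|\le|\Xi_1|$ of the convolution, with $\Xi=\Xi_1+\Xi_2$. There
$$\langle\Xi\rangle^s\lesssim\langle\Xi_1\rangle^s,\qquad\mathsf e_k\le\mathsf e_{k_1}\mathsf e_{k_2},\qquad\mathfrak a(\xi_1)\mathfrak b(\xi_2)\lessapprox\mathfrak a(\xi)\mathfrak b(0)\langle\Xi_2\rangle^{s-2}.$$
As $\langle\Xi\rangle^{-2}\in L^2$, Young's inequality $L^2*L^1\subset L^2$ proves (1).

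For (2) it suffices to show that $\mu(\xi)\lesssim\mu(\xi_1)\langle\Xi_2\rangle^2$ whenever $k_1k_2=0$. We have $\mu\approx\min(T,1+\eta_+/\kappa)$, where $\eta_+=\max(0,\eta\operatorname{sgn}k)$ for $k\neq0$ and $\eta_+=|\eta|$ for $k=0$. So it is enough that $\eta_+\le(\eta_1)_++|\Xi_2|$. This is clear if $k_2=0$. If $k_1=0\ne k_2$, it follows from $\eta\operatorname{sgn}k\le|\eta_1|+|\Xi_2|-|k|t$.

The vector version follows because $\langle k\rangle/\kappa$ is tame, is at most $1$, and equals $1$ at $0$. ∎

### 3.3. High frequencies and Taylor remainders

Lemma 5 gives $\|\nabla^jf\|_{L^2\cap L^\infty}\lessapprox T^{j+1}E$ for $j\le2$. Thus (H) holds with room to spare. By Lemma 3 and (2.1),
$$
\|f\|_{H^{j+2}}+\|Df\|_{H^j}\lesssim\nu^{-j/2-2}(\varepsilon+E),\qquad j+2\le N. \tag{3.10}
$$
Below, $C_1$ denotes exponents that depend only on $s$ and $K$. Since $\sup_t|Q|\le|Q(0)|+\int|DQ|$, $\langle\Xi\rangle\lesssim T_1\Lambda$ and $\mathsf e_k\le\nu^{-K}$,
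$$
\|Q\|_{\mathcal S}\lesssim\nu^{-C_1}\sup_t\big(\|Q\|_{H^s}+\|DQ\|_{H^s}\big). \tag{3.11}
$$
Apply this to $Q=R^{-n}\Lambda^{n+2}f$. If $n$ is large and $N\ge n+s+4$, we get
$$
\|\mathbf 1_{|\xi|\ge R}\Lambda^2f\|_{\mathcal S}\lesssim\nu^{-C_1}\lambda^{-n}(\varepsilon+E)\le\nu(\varepsilon+E). \tag{3.12}
$$
This determines $N$.

We also claim that
$$
G(\phi)\prec_1p,\qquad\Phi(\phi)\prec_2T^{1/2}p. \tag{3.13}
$$
For Taylor polynomials this follows from Lemma 6, since each additional factor $\phi$ costs $\lambda^{C_0}T^{1/2}E\le1$. A remainder has the form $\phi^nS(\phi)$ with $S$ smooth. By (3.10), (3.11) and the Moser estimates, its $\mathcal S$ norm is $\lesssim\nu^{-C_1}\sup_t\|\phi\|_{L^\infty}^{n-2}$. Since $\|\phi\|_{L^\infty}\lesssim TE\le\nu^{1/2}$, this is $\lesssim E^2$ for large $n$.

### 3.4. The linear estimate

Put $F^\sharp=\mathbb PF+\iota\,\mathbb Q(\phi v+\nu F)\times e_3$, which is divergence free. From (2.2),
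$$
\begin{aligned}
D_\nu\Delta w_2&=\partial_x\Delta\psi+\Delta(\mathbb PF)_2,\\
D_\nu(\phi-\nu\Delta\psi)&=-\Delta\psi+2\nu\partial_xv_2-\nu\nu_1\Delta^2\psi+g-\nu\operatorname{div}F .
\end{aligned}
$$
Consequently,
$$
\begin{aligned}
D_\nu\Delta W_2&=2\nu\partial_x^2v_2-\nu\nu_1\partial_x\Delta^2\psi+\Delta F^\sharp_2,\\
D_\nu W_3&=2\partial_x\partial_z\Delta^{-1}w_2+F^\sharp_3,\\
D_\nu W_1&=-W_2+\iota\nu\nu_1\partial_y\Delta\psi-(1-\iota)\partial_y\psi+F_1^\sharp\qquad(k=0\text{ only}).
\end{aligned}\tag{3.14}
$$

**Lemma 7.** *Suppose $F^\sharp=\mathbb P(X+DZ)$ with $Z_2=0$. Put $\mathcal F=\tau^{-1/2}(|g|+|\mathbb QF|)+|X|_*$. Then*
$$
E\lessapprox\varepsilon+\nu E+\|\mathcal F\|_{\mathcal N}+\big\|\mathbf 1_R|Z|_*\big\|_{\mathcal S}.
$$

*Proof.* Fix $\Xi$. The times at which $|\xi|\le R$ form an interval. At its left endpoint $t_1$, either $t_1=0$ or $|\xi|=R$. So the values $\mathcal Y(t_1)$, and all values outside the interval, are controlled by the data and (3.12). We work on this interval and first suppose $Z=0$.

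*The case $k\ne0$.* Set
$$
A=(\kappa/|\xi|)^{1/2}\phi,\qquad B=(\kappa|\xi|)^{1/2}\psi,\qquad q_2=\frac\mu\tau\frac{|\xi|^2}{\kappa^2}W_2,\qquad q_3=\mu W_3 .
$$
Since $W$ is divergence free, $\mathcal Y\approx|(A,B,q_2,q_3)|$. Let $\omega=-k\eta/(2|\xi|^2)$ and $\beta_0=|k|\kappa/|\xi|^2$. By (2.2) and (3.9),
$$
\dot A=-\omega A+|\xi|B+O(\mathcal F),\qquad\dot B=\omega B-|\xi|A-\nu_2|\xi|^2B+O(\beta_0\mathcal Y+\mathcal F).
$$
Define
$$
\mathcal E_{\rm ac}=|A|^2+|B|^2+2\vartheta\operatorname{Re}(A\bar B),\qquad\vartheta=\frac{\nu_2|\xi|}2-\frac\omega{1+|\xi|}.
$$
Then $|\vartheta|\le1/2$, and a direct computation gives
$$
\dot{\mathcal E}_{\rm ac}=-\nu_2|\xi|^2\mathcal E_{\rm ac}-\frac{2\omega}{1+|\xi|}(|A|^2-|B|^2)+2\dot\vartheta\operatorname{Re}(A\bar B)+O(\beta_0\mathcal Y^2+\mathcal F\mathcal Y).
$$
Here $|\omega|/(1+|\xi|)+|\dot\vartheta|\lesssim\beta_0+\nu R\lesssim\beta_0+1/T$.

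The weight $\mu$ is continuous and nonincreasing in time. The ratio $\mu/\tau$ increases only when $k\eta>0$ and $\tau>T$. There its logarithmic derivative is at most $|k|/\Lambda\le1/T$. By (3.14), (3.6) and (3.9), the source terms for $q_2$ and $q_3$ are bounded by a constant times
$$
\big(\nu R^{1/2}+\nu R^{3/2}\,\nu|\xi|^2+\beta_0\big)\mathcal Y+\mathcal F .
$$
Therefore $\mathcal E=\mathcal E_{\rm ac}+|q_2|^2+|q_3|^2\approx\mathcal Y^2$ satisfies
$$
\dot{\mathcal E}\le\big(-\tfrac12\nu|\xi|^2+C\beta_0+C/T\big)\mathcal E+C\mathcal F\mathcal E^{1/2}.
$$
By (3.4), $\beta_0$ has bounded integral. The cubic lower bound in (3.4) absorbs any factor $e^{C(t-t')/T}$. Hence
$$
\mathsf e_k\mathcal Y(t)\lesssim\mathsf e_k\mathcal Y(t_1)+\int_{t_1}^t\mathcal G(t,t')\,\mathsf e_k\mathcal F(t')\,dt'. \tag{3.15}
$$

*The case $k=0$.* Now $\xi$ is constant. Repeat the computation with $A=\tau^{-1/2}\phi$, $B=\tau^{-1/2}|\xi|\psi$ and $\omega=0$. The components $W_2,W_3$ solve forced heat equations. This gives (3.15) for every part of $\mathcal Y$ except $\mu W_1/\ell$.

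Since $\mu\le T\le\ell$, the source for $\mu W_1/\ell$ in (3.14) is
$$O\big(\gamma(|B|+\mu\tau|W_2|)+\mathcal F\big).$$
The bound $\int\mathcal G\gamma\lessapprox1$ then controls this component too.

*General $Z$.* Run the same argument with $W-\mathbb PZ$ in place of $W$. By (3.6), this changes $\mathcal Y$ by $O(|Z|_*)$. We have
$$
|\xi|^2(\mathbb PZ)_2=-\eta(kZ_1+lZ_3),\qquad(\mathbb PZ)_3=Z_3-l(kZ_1+lZ_3)/|\xi|^2,
$$
and $(\mathbb PZ)_1=Z_1$ when $k=0$. The terms containing $DZ$ cancel in (3.14).

The new sources come from viscosity, from the coupling terms, and from time derivatives of the coefficients just displayed. After weighting, they are $O\big((\gamma+|k|/\Lambda)|Z|_*\big)$. By (3.4) and (3.5), their $\mathcal N$ norm is $\lessapprox\|\mathbf 1_R|Z|_*\|_{\mathcal S}$. ∎

### 3.5. The nonlinear terms

**Lemma 8.** *There is a decomposition $F^\sharp=\mathbb P(X+DZ)$ with $Z=-\zeta\sigma$ and*
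$$\|\mathcal F\|_{\mathcal N}+\big\|\mathbf 1_R|Z|_*\big\|_{\mathcal S}\lessapprox T^{5/2}E^2.$$

*Proof.* Call a term *acceptable* if its $\mathcal N$ norm is $\lessapprox T^{5/2}E^2$. By (3.5), it suffices that it be $\prec_2\Theta$ on $|\xi|\le R$. We use (3.3) and Lemmas 5 and 6 throughout. By the definition of $\sigma$,
$$
F=-\mathcal V-v_2\sigma-\phi v_2e_1-\nabla\Pi,\qquad\mathcal V=v^h\cdot\nabla_hv+G(\phi)Lv,\qquad\Pi=\Phi(\phi)+\tfrac12v_2^2. \tag{3.16}
$$

**Step 1: simple products.** Since $p(0)\approx T^{1/2}$,
$$
\Pi,\ \phi v_2\prec_2T^{1/2}p,\qquad\phi v,\ [v_2\sigma]\prec_2T^{3/2}J\le\Theta . \tag{3.17}
$$
Likewise,
$$
\begin{aligned}
\partial_x(\phi v_1),\ v_1\partial_xv_2&\prec_2T\langle k\rangle p+T^{3/2}J\lesssim\Theta,\\
\partial_z(\phi v_3),\ v_3\partial_zv_2&\prec_2\kappa(p+T^{1/2})\lesssim\Theta .
\end{aligned}\tag{3.18}
$$

**Step 2: the term $\mathcal V$.** We show that
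$$
\mu[\mathcal V],\ \mathcal V_2\prec_2\Theta. \tag{3.19}
$$
We have $Lv=\nu\Delta v+\nu_1\Delta\nabla\psi$ and $[v],v_2,\nabla\psi\prec_1T$. Hence $[Lv],(Lv)_2\prec_1J^2$. By (3.13), the corresponding components of $G(\phi)Lv$ are $\prec_2T^{1/2}J^2$. This suffices because $\mu\le T$. The term $v^h\cdot\nabla_hv_2$ was bounded in (3.18).

For the horizontal transport, write $v^h=\bar v_1e_1+v^*$. Then $[v^*]\prec_1\mu^{-1/2}$, $\bar v_1\prec_1TJ\mu^{-1/2}$, and
$$
v^h\cdot\nabla_hv^h=v^*\cdot\nabla_hv^*+\bar v_1\partial_xv^*+v_3\,\partial_z\bar v_1\,e_1 .
$$
Lemma 6(1) gives $\mu[v^*\cdot\nabla_hv^*]\prec_2\mu\kappa\le TJ$. Each of the other two products has a factor independent of $x$. By Lemma 6(2),
$$
\mu[\bar v_1\partial_xv^*+v_3\partial_z\bar v_1e_1]\prec_2\mu^{1/2}(TJ+T\langle k\rangle)\le T^{3/2}J+T\langle k\rangle p\lesssim\Theta .
$$
This proves (3.19).

**Step 3: the acoustic forcing and a cancellation.** We have $|\mathbb QQ|\lesssim|[Q]|+|Q_2|$ for any vector $Q$. Also $\tau^{-1/2}\Lambda\,T^{1/2}p\le T^{3/2}J$. Thus (3.16)–(3.19) give
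$$\tau^{-1/2}(|g|+|\mathbb QF|)\prec_2\Theta.$$

Next, $F^\sharp=\mathbb P(X^0-\mathcal V-v_2\sigma)$, where
$$X^0=\iota\,\mathbb Q(\phi v+\nu F)\times e_3-\phi v_2e_1.$$
For any vector $Q$,
$$
\mathbb QQ\times e_3-Q_2e_1=-\big((\mathbb PQ)_2,\ (\mathbb QQ)_1,\ 0\big).
$$
By (3.6) and $\mu\le\tau$, it follows that $|X^0|_*\lesssim|\phi v|+T\nu|\mathbb QF|$. This also holds where $\iota=0$, since $\mu\lesssim1$ there. As $T\nu\le\tau^{-1/2}$ on $|\xi|\le R$, the term $|X^0|_*$ is acceptable. So is $|\mathcal V|_*$, by (3.19).

**Step 4: the normal form.** It remains to treat $v_2\sigma$, for which (3.17) lacks the weight $\mu$. By (3.7),
$$
v_2\sigma=D(\zeta\sigma)-\zeta D\sigma-(\partial_y\Lambda^{-2}g)\sigma+r\sigma .
$$
The first term is $-DZ$, and the other three go into $X$.

*The term $Z$.* We have $\mu[\zeta\sigma]\prec_2T^2J$, and $T^2J\lessapprox T^{5/2}$ on $|\xi|\le R$.

*The term $\zeta D\sigma$.* The gradient $\nabla\Pi$ cancels in (3.8). By Steps 1 and 2, the last three terms of (3.8) contribute $\prec_2TJ\Theta$ to $[D\sigma]$, and hence $\prec_1TJ\gamma$. The first two contribute $\prec_1\kappa+TJ\gamma$. Thus $[D\sigma]\prec_1\kappa+TJ\gamma$, a tame weight that is $O(1)$ at $0$. Therefore
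$$
\mu[\zeta D\sigma]\prec_2TJ+T^2J\gamma\lessapprox\Theta\qquad\text{on }|\xi|\le R .
$$

*The cubic term.* Since $|\partial_y\Lambda^{-2}g|\le|\phi v|$, we get $\mu[(\partial_y\Lambda^{-2}g)\sigma]\prec_3T^{7/2}J$. So this term is $\prec_2TJ$.

*The term $\bar r\sigma$.* We have
$$\bar r\prec_1\mu^{-1},\qquad[\sigma^{\ne}],\ \bar\sigma_3\prec_1TJ\mu^{-1},\qquad\bar\sigma_1\prec_1(T+\kappa)TJ\mu^{-1}.$$
Multiplication by $\bar r$ preserves $k$. Lemma 6(2) gives $|\bar r\sigma|_*\prec_2TJ$.

*The term $r^{\ne}\sigma$.* Here we use $\mathcal G\le1$ and integrate in time inside the convolution. Let $\Xi_1$ be the frequency of $r^{\ne}$ and $\Xi_2$ that of $\sigma$. By (3.4), $\int_0^{T_1}dt/\tau(\xi_1)\lessapprox\kappa(\xi_1)$. As in the proof of Lemma 6, it is then enough to check that, for $|\xi|\le R$,
$$
\mu(\xi)\,\kappa(\xi_1)\,TJ(\xi_2)\lessapprox T^{5/2}\min(\langle\Xi_1\rangle,\langle\Xi_2\rangle)^C .
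$$
If $|\Xi_1|\le|\Xi_2|$, use $\mu\le T$, the tameness of $J$, and $TJ(\xi)\lessapprox T^{3/2}$. If $|\Xi_2|\le|\Xi_1|$, use the tameness of $\kappa$, the bound $\mu\kappa\le\Lambda\lessapprox T^{3/2}$, and $J(\xi_2)\lessapprox\langle\Xi_2\rangle$. All terms are now acceptable. ∎

### 3.6. Proof of Proposition 4

By (3.11), $E$ is finite. It is continuous in $t_*$ by dominated convergence, because $\{\Xi:|\xi(t_*)|=R\}$ is a null set. At $t_*=0$ we have $E\lesssim\varepsilon$. As long as $E\le T^{-5/2}$, Lemmas 7 and 8 give
$$
E\lessapprox\varepsilon+\nu E+T^{5/2}E^2 .
$$
Since $T^{5/2}\varepsilon\le\nu^\delta$, continuity yields $E\lessapprox\varepsilon$. By Lemma 3 the solution extends to $T_1$. Lemma 5 gives (3.1) and the bound on $\bar v_1$.

For the last bound, put $v_\perp=(v_2,v_3)$ and $\mathbf m=\overline{\rho v_\perp}$. Averaging the conservative form of (1.1) gives
$$
\partial_t\bar\phi+\operatorname{div}\mathbf m=0,\qquad
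\partial_t\mathbf m+\nabla\bar\phi-L\mathbf m=-\operatorname{div}\overline{\rho v_\perp\otimes v_\perp}-\nabla\,\overline{P(\rho)-P(1)-\phi}-L\,\overline{\phi v_\perp}.
$$
In the coordinates $(x-ty,y,z)$, the $H^{s-1}$ norm of $(\phi,v_\perp)$ is $\lessapprox T^{1/2}\varepsilon$. This change of coordinates preserves $x$-averages. Hence the right side and $\mathbf m-\bar v_\perp$ are $\lessapprox T\varepsilon^2$ in $H^{s-3}$.

The left side generates a contraction semigroup on $H^m$. So the forcing contributes $\lessapprox T^2\varepsilon^2$ over $[0,T_1]$, which proves (3.2). ∎

## 4. Linear stability of streaks

Write $u=\bar v_1$ and $b=(0,\bar v_2,\bar v_3)$. Measure the average by
$$
\mathsf a(t)=\nu^{-1}\|(\bar\phi,b)\|_{H^m}+\|\nabla u\|_{H^{m-1}} .
$$
Let $\mathcal Q(f)=(g,F)$ be the nonlinearity in (2.1), and put
$$\mathcal R=\mathcal Q(f)-\mathcal Q(\bar f)-\mathcal Q'(\bar f)f^{\ne}.$$
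Then $\bar f$ solves (2.1) with additional forcing $\bar{\mathcal R}$. The part $f^{\ne}$ solves the linearization about $\bar f$ with forcing $\mathcal R^{\ne}$.

**Proposition 9.** *There are an integer $m\geq5$ and constants $a_*,c_1>0$ such that, if $\mathsf a\le a_*$ on $[t_0,t]$, then*
$$
\|f^{\ne}(t)\|_{H^{-1}}\lesssim\nu^{-50}\Big(e^{-c_1\nu^{1/3}(t-t_0)}\|f^{\ne}(t_0)\|+\int_{t_0}^te^{-c_1\nu^{1/3}(t-t')}\|\mathcal R(t')\|\,dt'\Big).
$$

*Proof.* In this proof $f=(\phi,v)$ denotes $f^{\ne}$, so $|k|\gtrsim1$. Apart from $\mathcal R^{\ne}$, the right sides in (2.1) are now
$$
\begin{aligned}
g&=-u\partial_x\phi-b\cdot\nabla\phi-\phi\operatorname{div}b-\bar\phi\operatorname{div}v-v\cdot\nabla\bar\phi,\\
F&=-u\partial_xv-(v\cdot\nabla u)e_1-b\cdot\nabla v-v\cdot\nabla b-\nabla(\Phi'(\bar\phi)\phi)-G(\bar\phi)Lv-G'(\bar\phi)\phi L\bar v .
\end{aligned}\tag{4.1}
$$

**Step 1: the multiplier.** Define
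$$
M=\exp\frac{25\operatorname{arcsinh}(\eta/k)}{\langle\nu\xi\rangle},\qquad\beta=\frac1{\langle\eta/k\rangle\langle\nu\xi\rangle},\qquad d=\frac{\nu|\xi|^2}{\langle\nu\xi\rangle^2},\qquad\Gamma=\beta+d .
$$
Considering $\nu|\xi|\le1$ and $\nu|\xi|\ge1$ separately, we find
$$
\frac{|k|}{|\xi|}\le2(\beta+\nu d),\qquad\Gamma\gtrsim\nu^{1/3},\qquad\frac{\nu|\xi|}{\langle\nu\xi\rangle}=(\nu d)^{1/2}\lesssim\nu^{1/3}\Gamma. \tag{4.2}
$$
Since $|\operatorname{arcsinh}(\eta/k)|\le\log(1/\nu)+\log\langle\nu\xi\rangle+C$,
$$
M^{\pm1}\lesssim\nu^{-25},\qquad\nabla_{\eta,l}\log M=\frac{25\beta}k(1,0)+O\Big(\frac{\nu\log(1/\nu)}{\langle\nu\xi\rangle}\Big). \tag{4.3}
$$

Call a weight *moderate* if $\mathfrak a(\xi)\lesssim\mathfrak a(\xi')\langle\xi-\xi'\rangle^C$ whenever $k=k'$, with $C$ absolute. The weights $|\xi|,\beta,d,\Gamma$ are moderate. So is $M$, with $C=100$. For $|\xi-\xi'|\ge\nu^{-1/2}$ this follows from the first bound in (4.3). For $|\xi-\xi'|\le\nu^{-1/2}$, the variation of $\langle\nu\xi\rangle^{-1}$ changes $\log M$ by $O(1)$, and
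$$|\operatorname{arcsinh}X-\operatorname{arcsinh}X'|\le2\log\langle X-X'\rangle+C.$$

Write $\mathcal O(\mathfrak a)$ for an operator that preserves $k$ and whose Fourier kernel is bounded by $\mathfrak a(\xi)h(\xi-\xi')$, where $\|\langle\cdot\rangle^{m/2}h\|_{L^1}\lesssim a_*$. We fix $m$ so large that the finitely many moderate weights used below can be moved between $\xi$ and $\xi'$ before applying Young's inequality.

**Step 2: the system.** Put $B=|\xi|\psi$, $V=(B,w_2,w_3)$ and $Y=(\phi,V)=\mathsf S(\xi)f$. The matrix $\mathsf S$ is bounded, and $|\nabla_{\eta,l}\mathsf S|\lesssim1/|\xi|$. For the column acting on $v_1$, both bounds improve by a factor $|k|/|\xi|$. Conversely, since $\operatorname{div}w=0$,
$$
\frac{|k|}{|\xi|}|v_1|+|v_2|+|v_3|+\frac{|\operatorname{div}v|}{|\xi|}\lesssim|V|. \tag{4.4}
$$
By (2.2) and (4.1),
$$
DY+u\partial_xY+(b\cdot\nabla\phi,0,0,0)=(\mathsf A+\mathsf K)Y+\mathcal BY+\mathsf S\mathcal R^{\ne},
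$$
where
$$
\begin{aligned}
\mathsf AY&=\big(|\xi|B,\ -|\xi|\phi-\nu_2|\xi|^2B,\ -\nu|\xi|^2w_2,\ -\nu|\xi|^2w_3\big),\\
\mathsf KY&=\frac k{|\xi|}\Big(0,\ -\frac\eta{|\xi|}B+2iw_2,\ \frac{2\eta}{|\xi|}w_2+iB,\ \frac{2l}{|\xi|}w_2\Big),
\end{aligned}
$$
and $\mathcal B$ collects the remaining terms. Note that $|\mathsf K|\le4|k|/|\xi|$.

Put $\Gamma_\phi=\Gamma$ and $\Gamma_V=\Gamma+\nu|\xi|^2$. We claim that the blocks of $\mathcal B$ satisfy
$$
\mathcal B_{ij}=\mathcal O\big((\Gamma_i\Gamma_j)^{1/2}\big),\qquad i,j\in\{\phi,V\}. \tag{4.5}
$$
The terms $[\mathsf S,u]\partial_xf$ and $\mathsf S(0,(v\cdot\nabla u)e_1)$ are $\mathcal O(|k|/|\xi|)Y$. This follows from the mean value theorem, the bounds on $\mathsf S$, and (4.4). Only $\nabla u$ enters.

All other coefficients in (4.1) are $O(a_*\nu)$ in $H^{m-2}$. The component $v_1$ occurs only through $\operatorname{div}v$ or in $F_1$, and in the latter case $\mathsf S$ supplies the factor $|k|/|\xi|$. So these terms contribute $\mathcal O(\nu)$ to the $\phi\phi$ block, $\mathcal O(\nu|\xi|)$ to the mixed blocks, and $\mathcal O(\nu|\xi|^2)$ to the $VV$ block. With (4.2), this proves (4.5).

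**Step 3: the energy.** Let $\theta=c_0\nu|\xi|\langle\nu\xi\rangle^{-2}$, with $c_0>0$ small and fixed. Define the symmetric matrix $\mathsf H(\xi)$ by
$$\mathsf HY\cdot\bar Y=M^2\big(|Y|^2+2\theta\operatorname{Re}(\phi\bar B)\big),$$
where the bar here is complex conjugation. Set
$$
\mathcal H=\langle\mathsf HY,Y\rangle,\qquad\mathcal D=\|\Gamma_\phi^{1/2}M\phi\|^2+\|\Gamma_V^{1/2}MV\|^2 .
$$
We estimate the contributions to $\dot{\mathcal H}$. Since $\theta|\xi|=c_0d$ and $\nu d\le1$,
$$
2\operatorname{Re}(\mathsf H\mathsf AY\cdot\bar Y)\le-M^2\big(c_0d|\phi|^2+\nu|\xi|^2|V|^2\big).
$$
The Couette transport contributes $-k\partial_\eta\mathsf H$. By (4.2), (4.3) and $|\nabla\theta|\lesssim\nu\langle\nu\xi\rangle^{-2}$,
$$
-k\partial_\eta\mathsf H\le M^2\big(-25\beta+o(1)\Gamma\big),\qquad|k||\nabla_{\eta,l}\mathsf H|\lesssim M^2\Gamma,
$$
where $o(1)\to0$ as $\nu\to0$. Also $2|\mathsf H\mathsf K|\le24M^2(\beta+\nu d)$. These three contributions add up to at most $-c\mathcal D$.

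The variable-coefficient terms are all $O(a_*\mathcal D)$, for the following reasons.

- The operator $u\partial_x$ is skew-adjoint. It contributes only the commutator $[\mathsf H,u]\partial_x=\mathcal O(M^2\Gamma)$.
- For $\mathcal B$, use (4.5). For the cross term in $\mathsf H$, use also $\theta\Gamma_V^{1/2}\lesssim\Gamma^{1/2}$.
- The pairing of $b\cdot\nabla\phi$ with $M^2\theta B$ is of the same type as a mixed block.
- The pairing of $b\cdot\nabla\phi$ with $M^2\phi$ reduces, after integration by parts, to $(\operatorname{div}b)M^2$ and $[M^2,b]\cdot\nabla$. Both are $\mathcal O(M^2\Gamma)$, because $\nu|\xi||\nabla_{\eta,l}\log M|\lesssim\nu|\xi|/\langle\nu\xi\rangle\lesssim\Gamma$.

For small $a_*$ we conclude that
$$
\dot{\mathcal H}+2c_1\nu^{1/3}\mathcal H\lesssim\nu^{-25}\mathcal H^{1/2}\|\mathcal R\| .
$$
Finally, (4.3) and (4.4) give $\nu^{25}\|f\|_{H^{-1}}\lesssim\mathcal H^{1/2}\lesssim\nu^{-25}\|f\|$. ∎

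## 5. The streamwise average

Put
$$\mathcal D_0=\|\nabla b\|_{H^m}^2+\|\nabla\bar\phi\|_{H^{m-1}}^2,\qquad\mathcal D_1=\|\nabla^2u\|^2_{H^{m-1}}.$$

**Lemma 10.** *After decreasing $a_*$, if $\mathsf a\le a_*$ on $[t_0,t]$, then*
$$
\mathsf a(t)^2+\int_{t_0}^t\big(\nu^{-1}\mathcal D_0+\nu\mathcal D_1\big)\lesssim\Big(\mathsf a(t_0)+\nu^{-1}\int_{t_0}^t\|\mathcal R\|_{H^m}\Big)^2 .
$$

*Proof.* Let $\varrho=1+\bar\phi$, $U=y+u$ and $D_b=\partial_t+b\cdot\nabla$. Up to the forcing $\bar{\mathcal R}$,
$$
D_b\bar\phi+\varrho\operatorname{div}b=0,\qquad D_bb+\varrho^{-1}P'(\varrho)\nabla\bar\phi=\varrho^{-1}Lb,\qquad D_bU=\nu\varrho^{-1}\Delta u. \tag{5.1}
$$

*The density and transverse velocity.* For a small fixed $c_2>0$, define
$$
\begin{aligned}
\mathcal E_0={}&\int\Big(\varrho|b|^2+2\varrho\int_1^\varrho\frac{P(r)-P(1)}{r^2}\,dr\Big)+\sum_{1\le|\alpha|\le m}\int\Big(\frac{P'(\varrho)}\varrho|\partial^\alpha\bar\phi|^2+\varrho|\partial^\alpha b|^2\Big)\\
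&+c_2\nu\sum_{|\alpha|\le m-1}\int\partial^\alpha b\cdot\nabla\partial^\alpha\bar\phi .
\end{aligned}
$$
Then $\mathcal E_0\approx\|(\bar\phi,b)\|_{H^m}^2$. The first integral is the physical energy, and produces no cubic error. The second sum is treated as in Lemma 3. Its commutators are products of differentiated factors, so they are $O(\mathcal D_0)$ in $L^2$. The quadratic part of the derivative of the last sum, without its prefactor, is at most $-\frac12\|\nabla\bar\phi\|^2_{H^{m-1}}+C\|\nabla b\|^2_{H^m}$. Hence
$$
\dot{\mathcal E}_0+c\nu\mathcal D_0\le C\mathcal E_0^{1/2}\big(\mathcal D_0+\|\mathcal R\|_{H^m}\big).
$$
Since $\mathcal E_0^{1/2}\lesssim a_*\nu$, the first term on the right is absorbed. This gives the stated bounds on $(\bar\phi,b)$ and $\mathcal D_0$.

*The streak.* Use the potential vorticity $q=\partial_yU/\varrho-1=(\partial_yu-\bar\phi)/\varrho$. Up to forcing,
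$$
\begin{aligned}
\varrho D_bq&=\partial_zb_3\,\partial_yU-\partial_yb_3\,\partial_zu+\nu\partial_y(\varrho^{-1}\Delta u),\\
D_b\partial_zu&=-\partial_zb\cdot\nabla U+\nu\partial_z(\varrho^{-1}\Delta u).
\end{aligned}
$$
Let
$$\mathcal E_1=\int\varrho\Big(q^2+|\partial_zu|^2+\sum_{2\le|\alpha|\le m}|\partial^\alpha u|^2\Big).$$
Poincaré's inequality in $z$ gives $\|\partial_zu\|\lesssim\mathcal D_1^{1/2}$. Because $\partial_zb_3$ has zero mean in $z$, it also gives
$$
\Big|\int q\,\partial_zb_3\,\partial_yU\Big|\lesssim\|\partial_zb_3\|\,\|\partial_z(q\,\partial_yU)\|\lesssim\mathcal D_0^{1/2}\big(\mathcal D_1^{1/2}+\mathcal D_0^{1/2}\big).
$$
The other two inviscid terms contain both $\nabla b$ and $\partial_zu$, and obey the same bound. The viscous terms add up to
$$
-\nu\int\varrho^{-1}\Delta u\,\big(\partial_yq+\partial_z(\varrho\,\partial_zu)\big)\le-\tfrac\nu2\|\nabla^2u\|^2+C\nu\mathcal D_0 .
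$$
For $2\le|\alpha|\le m$ we have $\|\partial^\alpha u\|\lesssim\mathcal D_1^{1/2}$ and, up to forcing,
$$
(D_b-\nu\varrho^{-1}\Delta)\partial^\alpha u=O_{L^2}\big(\mathcal D_0^{1/2}+a_*\nu^2\mathcal D_1^{1/2}\big).
$$
Combining these estimates, restoring the forcing and using Young's inequality,
$$
\dot{\mathcal E}_1+c\nu\mathcal D_1\le C\nu^{-1}\mathcal D_0+C\mathcal E_1^{1/2}\|\mathcal R\|_{H^m}.
$$
The integral of $\nu^{-1}\mathcal D_0$ has already been bounded. Since $\mathcal E_1^{1/2}+\|\bar\phi\|\approx\|\nabla u\|_{H^{m-1}}+\|\bar\phi\|$, the lemma follows. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Take $m,a_*,c_1$ from Sections 4 and 5. Put $n=4m+11$ and $K=4(n+40)$. Choose $N\ge n$ as in Proposition 4.

That proposition gives the conclusions on $[0,T_1]$. In particular, $\mathsf a\lesssim a$ there, and $\|f^{\ne}(T_1)\|\le\nu^{K-1}\varepsilon$. Note that $a\le c+\nu^\delta$ and $a\lesssim\varepsilon/\nu$.

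For $t\ge T_1$, put $\mathsf z(t)=e^{-c_1\nu^{1/3}(t-T_1)}$ and make the bootstrap assumptions
$$
\mathsf a(t)\le C_2a,\qquad\|f^{\ne}(t)\|_{H^{m+2}}\le\nu^{K/2}\varepsilon\,\mathsf z(t)^{3/4}. \tag{6.1}
$$
Here $C_2$ is a large constant, and $c,\nu_0$ are chosen afterwards. Then $\mathsf a\le a_*$ and (H) hold.

Lemma 3 gives $\|\nabla f\|_{H^{n-1}}\lesssim\nu^{-n}\varepsilon$. By interpolation,
$$
\|f^{\ne}\|_{H^{m+2}}\le\|f^{\ne}\|_{H^{-1}}^{3/4}\|f^{\ne}\|_{H^n}^{1/4}\lesssim\|f^{\ne}\|_{H^{-1}}^{3/4}(\nu^{-n}\varepsilon)^{1/4}. \tag{6.2}
$$
At $t=T_1$ this inequality uses only Proposition 4, and shows that (6.1) holds there with room to spare.

The remainder $\mathcal R$ is at least quadratic in $f^{\ne}$, and involves $\bar v$ only through $L\bar v$. Taylor's formula and the Moser estimates give
$$
\|\mathcal R\|_{H^m}\lesssim(1+\|\nabla\bar f\|_{H^{m+1}})\|f^{\ne}\|_{H^{m+2}}^2\lesssim\nu^{K-n}\varepsilon\,\mathsf z^{3/2}.
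$$
Thus $\int_{T_1}^t\|\mathcal R\|_{H^m}\le\nu a$. Lemma 10 gives $\mathsf a\le C_2a/2$ if $C_2$ is large.

Proposition 9 gives $\|f^{\ne}\|_{H^{-1}}\lesssim\nu^{K-n-51}\varepsilon\,\mathsf z$. By (6.2),
$$
\|f^{\ne}\|_{H^{m+2}}\lesssim\nu^{3K/4-n-39}\varepsilon\,\mathsf z^{3/4}=\nu\cdot\nu^{K/2}\varepsilon\,\mathsf z^{3/4}.
$$
Both assumptions in (6.1) are improved.

Since $\partial_tu$ is bounded in $L^2$, the norm $\|f\|$ stays finite on bounded time intervals. By Lemma 3, so does $\|f\|_{H^N}$. Hence the solution is global and (6.1) holds for all $t\geq T_1$. As $\nu^{K/2}=e^{-\nu^{1/3}T_1/2}$, the stated estimates follow.

Finally, $\|\nabla(\bar\phi,b,\nabla u)\|^2$ is integrable in time by Lemma 10, and has bounded derivative by (5.1). It therefore tends to $0$. Since $(\bar\phi,b,\nabla u)$ is bounded in $H^{m-1}$, interpolation gives its convergence to $0$ in $W^{1,\infty}$. ∎

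### Proof of Theorem 2

If $\varepsilon\le c\nu$, then $a\lesssim\varepsilon/\nu$, and the upper bound follows from Theorem 1.

For the lower bound, fix a smooth, compactly supported, divergence-free field $b^*=(0,b_2^*,b_3^*)(y,z)$ with $\|b^*\|_{H^N}=1$ and $\partial_zb_2^*\not\equiv0$. Take $f(0)=(0,\varepsilon b^*)$. The solution is independent of $x$ and solves (5.1) exactly. Let $t_0=\vartheta/(\varepsilon+\nu)$, where $\vartheta>0$ is a small fixed constant.

Use the energy $\mathcal E_0$ at order $N$, without its cross term. While it is small, it satisfies $\dot{\mathcal E}_0\le C\mathcal E_0^{3/2}$, uniformly in $\nu$. The linear equation for $u$ gives
$$\tfrac d{dt}\|u\|_{H^N}\lesssim\|(\bar\phi,b)\|_{H^N}(1+\|u\|_{H^N})$$
in the equivalent norm weighted by $\varrho$. So the solution exists on $[0,t_0]$, with
$$
\|(\bar\phi,b)\|_{H^N}\lesssim\varepsilon,\qquad\|u\|_{H^N}\lesssim\varepsilon t .
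$$

The pair $(\bar\phi,b-\varepsilon b^*)$ has zero initial data. It solves the linear inviscid acoustic system with forcing $O(\varepsilon^2+\nu\varepsilon)$ in $H^1$. Hence $\|b-\varepsilon b^*\|_{H^1}\lesssim\vartheta\varepsilon$ on $[0,t_0]$. It follows that
$$
\partial_tu=-b_2-b\cdot\nabla u+\nu\varrho^{-1}\Delta u=-\varepsilon b_2^*+O_{H^1}(\vartheta\varepsilon).
$$
For small $\vartheta$ we conclude that
$$
\|\partial_zv_1(t_0)\|\ge\tfrac12\varepsilon t_0\|\partial_zb_2^*\|\gtrsim\frac\varepsilon{\varepsilon+\nu},
$$
which is the required lower bound. ∎

## References

1. P. Antonelli, M. Dolce, P. Marcati, *Linear stability analysis of the homogeneous Couette flow in a 2D isentropic compressible fluid*, Ann. PDE 7 (2021); arXiv:2101.01696.
2. J. Bedrossian, P. Germain, N. Masmoudi, *On the stability threshold for the 3D Couette flow in Sobolev regularity*, Ann. of Math. 185 (2017), 541–608.
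3. J. Bedrossian, P. Germain, N. Masmoudi, *Dynamics near the subcritical transition of the 3D Couette flow I, II*, arXiv:1506.03720 and arXiv:1506.03721.
4. Q. Chen, D. Wei, Z. Zhang, *Transition threshold for the 3D Couette flow in a finite channel*, arXiv:2006.00721.
5. T. Ellingsen, E. Palm, *Stability of linear flow*, Phys. Fluids 18 (1975).
6. F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).
7. F. Huang, R. Li, L. Xu, *Nonlinear stability threshold for compressible Couette flow*, arXiv:2409.01142.
8. S. Kawashima, *Systems of a hyperbolic–parabolic composite type, with applications to the equations of magnetohydrodynamics*, doctoral thesis, Kyoto University, 1983.
9. M. Li, C. Wang, Z. Zhang, *Nonlinear stability of 2-D Couette flow for the compressible Navier–Stokes equations at high Reynolds number*, arXiv:2508.07291.
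10. R. Li, F. Wang, L. Xu, Z. Zhang, *Nonlinear stability threshold for 3D compressible Couette flow*, arXiv:2605.07538.
11. A. Matsumura, T. Nishida, *The initial value problem for the equations of motion of viscous and heat-conductive gases*, J. Math. Kyoto Univ. 20 (1980).
12. J. Shatah, *Normal forms and quadratic nonlinear Klein–Gordon equations*, Comm. Pure Appl. Math. 38 (1985).
13. D. Wei, Z. Zhang, *Transition threshold for the 3D Couette flow in Sobolev space*, Comm. Pure Appl. Math. 74 (2021); arXiv:1803.01359.
14. L. Zeng, Z. Zhang, R. Zi, *Linear stability of the Couette flow in the 3D isentropic compressible Navier–Stokes equations*, SIAM J. Math. Anal. 54 (2022); arXiv:2105.10200.
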